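\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\St}{\mathbf{S}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\pen}{pen}

\begin{document}

\title[Can the Wave SPDE Bounce Off Zero?]{Can the Stochastic Wave Equation Bounce Off Zero?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wave equation on a circle, driven by space-time white noise and reflected at zero:
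\[
\partial_t^2u=\partial_x^2u+f(u)+\dot W+\mu,\qquad u\ge0,\quad \mu\ge0,\quad \int u\,d\mu=0.
\]
The drift $f$ may vanish, or may be as singular as $u^{-\alpha}$ with $\alpha<3$. For positive initial data of finite energy we prove the following.

(i) For almost every realization of the noise, there is exactly one global solution whose collisions with zero are elastic.

(ii) Every repulsive penalization converges to this solution. In particular, with additive noise, the truncated solutions of Lin and Mueller converge for all time, and not only until they reach zero.

(iii) If $f=0$, the zero set has Hausdorff dimension $1/2$ and contains at most two points at any one time.
\end{abstract}
\maketitle

\section{Introduction}

Once a stochastic process is known to reach the boundary of its state space, the next question is what it does there. For a diffusion on the half line, the basic answer is Skorokhod's equation
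\[
dX=f(X)\,dt+dB+dL,\qquad X\ge0,\quad dL\ge0,\quad \int X\,dL=0.
\]
These conditions determine $L$. The solution can be constructed by penalization, that is, by replacing $dL$ with a strong restoring force.

Nualart and Pardoux \cite{NP92} carried this over to the heat equation with additive space-time white noise, and multiplicative noise was treated in \cite{DP93,XZ09}. Zambotti \cite{Zam01} identified the invariant measure as a Bessel bridge. Dalang, Mueller and Zambotti \cite{DMZ06} showed that the solution never has more than four zeros at once. This theory rests on the comparison principle.

The wave equation has no such principle, and much less is known about it. Lin and Mueller \cite{LM18} studied the stochastic wave equation with drift $u^{-\alpha}$. They proved that it can hit zero if $\alpha<1$, and cannot if $\alpha>3$. Their solution is the limit of the solutions with drift $(u\vee\frac1n)^{-\alpha}$ up to the first zero, after which it is sent to a cemetery state.

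There is a good reason to stop at that point. A string has inertia, so Skorokhod's conditions do not say how strongly it rebounds. For an unforced string one adds conservation of energy. Existence and uniqueness then go back to Amerio and Prouse \cite{AP75} and Schatzman \cite{Sch80}. For a flat obstacle, Bamberger and Schatzman \cite{BS83} found an explicit formula and proved convergence of a penalization; see also \cite{FF19}. With an external force, even a smooth one, conservation of energy does not give uniqueness for a single bouncing particle \cite{Sch78}. In the random setting, the closest earlier work is that of Kim \cite{Kim08}, who constructed martingale solutions of a stochastic wave equation with reflection. For a randomly forced string constrained along its whole length, we know of no uniqueness theorem and no construction of strong solutions. Nor do we know of an existence theorem for space-time white noise, where the energy is infinite.

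In this paper we show that the problem with white noise is well posed. Let $\I=\R/J\Z$, and let $\dot W$ be white noise on $[0,\infty)\times\I$. We look for a continuous function $u$ and a measure $\mu$ such that
\begin{equation}\label{eq:main}
\begin{gathered}
\partial_t^2u=\partial_x^2u+f(u)+\dot W+\mu,\qquad u\ge0,\quad\mu\ge0,\quad\int u\,d\mu=0,\\
u(0,x)=u_0(x),\qquad \partial_tu(0,x)=u_1(x).
\end{gathered}
\end{equation}

We need a collision law which does not mention energy. Extend $u$ periodically in $x$, and use the characteristic coordinates
\[
\xi=(t+x)/2,\qquad \eta=(t-x)/2.
\]
Write $a\le b$ if the inequality holds in both of these coordinates. A \emph{rectangle} is a set $R=[a,b]=\{z:a\le z\le b\}$. Its other two corners $a',a''$ are its \emph{side corners}, and $[a,a']$, $[a,a'']$ are its \emph{lower sides}. Put
\begin{align*}
u[R]&=u(a)+u(b)-u(a')-u(a''),\\
\pen_u(R)&=\Big(u(a)-\min_{[a,a']}u-\min_{[a,a'']}u\Big)^+.
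\end{align*}
The first quantity measures the impulse which the string receives in $R$. For the second, take the free wave which agrees with $u$ on the lower sides. Then $\pen_u(R)$ is the depth to which this wave penetrates below zero in $R$. On a rectangle, the formula of \cite{BS83} for the unforced string reads $u[R]=2\pen_u(R)$.

\begin{definition}
A continuous function $u\ge0$ is \emph{elastic} if for every $T$ there exist $\beta>1/2$ and $C<\infty$ such that
\begin{equation}\label{eq:elastic}
\big|u[R]-2\pen_u(R)\big|\le Cr^\beta
\end{equation}
for all $r>0$ and all rectangles $R\subset\{0\le t\le T\}$ with sides at most $r$.
\end{definition}

With white noise, the natural size of either term near a zero is $r^{1/2}$. So \eqref{eq:elastic} asks only that the deterministic law hold to leading order, in the spirit of Davie's definition of solutions to rough equations \cite{Dav08}.

Our hypotheses are as follows.

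\medskip
\noindent\textbf{Assumptions}
\begin{enumerate}
\item[(i)] $u_0\in H^1(\I)$ is strictly positive, and $u_1\in L^2(\I)$.
\item[(ii)] $f:(0,\infty)\to\R$ is locally Lipschitz, bounded below, and bounded on $[1,\infty)$. We set $f(0)=0$.
\item[(iii)] $|f'(y)|\le C(1+y^{-\alpha-1})$ for some $\alpha\in(0,3)$.
\end{enumerate}
\medskip

Examples are $f=0$, a constant gravitational force, and $f(y)=y^{-\alpha}$.

\begin{theorem}\label{th:1}
There is an adapted process $u$ such that, with probability one, $u$ is an elastic solution of \eqref{eq:main} for all $t\ge0$, and \eqref{eq:main} has no other elastic solution for the same realization of the noise.
\end{theorem}

Competing solutions are not required to be adapted.

A \emph{penalization} is a sequence of Lipschitz functions $f_n:\R\to\R$, bounded below by a common constant $-C_0\le0$, such that for every $\eps>0$
\[
f_n\to f\text{ uniformly on }[\eps,\infty),\qquad \int_{-\eps}^{\eps}f_n(y)\,dy\to\infty.
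\]
One example is $f_n(y)=f(y\vee\frac1n)+ny^-$. Let $u_n$ solve
\begin{equation}\label{eq:pen}
\partial_t^2u_n=\partial_x^2u_n+f_n(u_n)+\dot W
\end{equation}
with initial data $(u_0,u_1)$.

\begin{theorem}\label{th:2}
For every penalization, $u_n$ converges in probability, uniformly on compact sets, to the solution $u$ of Theorem \ref{th:1}.
\end{theorem}

The truncations $(y\vee\frac1n)^{-\alpha}$ of \cite{LM18} form a penalization. So for additive noise and every $\alpha<3$, their solutions converge for all time, and no cemetery state is needed.

\begin{theorem}\label{th:3}
With probability one, the following hold.
\begin{enumerate}
\item[(i)] For every $t$, the function $u(t,\cdot)$ has at most two zeros on $\I$.
\item[(ii)] The zero set of $u$ has Hausdorff dimension at most $1/2$, with equality if $\mu\neq0$.
\item[(iii)] If $f\le0$, then $\mu\ne0$.
\end{enumerate}
\end{theorem}

The proofs have three ingredients. First, along any curve which is nowhere timelike, a limit of the $u_n$ is dominated in law by a positive Brownian loop. Second, this forces the collisions to be elastic. The rule $u[R]=2\pen_u(R)$ is a two-parameter form of Pitman's transform \cite{Pit75}, and no other rebound leaves the outgoing waves locally Brownian. Third, one layer of collisions can turn a perturbation of size $\delta$ into one of size at most $\delta^c$. This loss would be fatal if it were repeated often. But at resolution $\delta$, a causal chain meets only $o(\log\log\frac1\delta)$ layers.

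The paper is organized as follows. Section \ref{sec:tech} contains the rigorous formulation and states the domination result, which is proved in the appendix. Section \ref{sec:uniq} gives the uniqueness argument, which is deterministic. Section \ref{sec:exist} completes the proofs of Theorems \ref{th:1} and \ref{th:2}, and Section \ref{sec:zeros} proves Theorem \ref{th:3}.

We leave two problems open. The noise in \cite{LM18} may be multiplicative, while our domination argument needs it to be additive. We also exclude $\alpha=3$. There the drift survives at small scales, so \eqref{eq:elastic} should be replaced by a different law.

\section{Technicalities}\label{sec:tech}

\subsection{Rigorous Formulation of the Reflected Equation}

We extend functions, measures and the noise periodically to $x\in\R$, and write $\St_T=[0,T]\times\R$. Lengths and areas refer to the coordinates $(\xi,\eta)$. Thus $|z-z'|$ is the maximum norm, $dz=d\xi\,d\eta=\frac12dt\,dx$, and $|E|$ is the area of $E$. A \emph{characteristic} is a line on which $\xi$ or $\eta$ is constant. A \emph{cell of mesh $h$} is a closed square of the grid $h\Z^2$. Increasing $\alpha$ if necessary, we assume that $2<\alpha<3$. Constants in almost sure statements may be random.

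Let $\LL(z)=\{y\le z\}\cap\{t\ge0\}$ be the backward light cone. The solution of the linear equation is
\[
w(t,x)=\frac{u_0(x+t)+u_0(x-t)}2+\frac12\int_{x-t}^{x+t}u_1+\frac12W(\LL(t,x)).
\]
Equation \eqref{eq:pen} means that $u_n(z)=w(z)+\int_{\LL(z)}f_n(u_n)$, and it has a unique continuous solution, which is adapted; see \cite{Wal86}.

A \emph{solution} of \eqref{eq:main} is a continuous periodic function $u\ge0$ such that $f(u)$ is locally integrable and
\begin{equation}\label{eq:mild}
u(z)=w(z)+\int_{\LL(z)}f(u)+\tfrac12\mu(\LL(z))
\end{equation}
for some Radon measure $\mu\ge0$ carried by $\{u=0\}$. Since $\mu(\LL(z))$ is continuous in $z$, the measure $\mu$ charges no characteristic. Hence for every rectangle,
\begin{equation}\label{eq:incr}
u[R]=w[R]+\int_Rf(u)+\tfrac12\mu(R).
\end{equation}

\subsection{The Corner Inequality}

Define the increasing function
\[
\omega(s)=\sqrt s\,\log(e+1/s).
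\]
Almost surely, for every $T$ there is a constant $C$ such that in $\St_T$,
\begin{equation}\label{eq:noise}
|w[R]|\le C\omega(|R|),\qquad |w(z)-w(z')|\le C\omega(|z-z'|).
\end{equation}
Since $w[R]=\frac12W(R)$, the first bound follows from the uniform modulus $\sqrt{2|R|\log(1/|R|)}$ for rectangular increments of the Brownian sheet \cite{OP73}. The second is the usual Gaussian chaining bound.

As $\mu\ge0$ and $f$ is bounded below, \eqref{eq:incr} gives
\begin{equation}\label{eq:corner}
u(a')+u(a'')\le u(a)+u(b)+C\omega(|R|),\qquad R=[a,b]\subset\St_T.
\end{equation}
This is a rectangular form of the monotonicity along light cones used in \cite{LM18}.

\subsection{Regular Solutions}

Call a rectangle $R=[a,b]$ \emph{low} if
\[
\max(u(a),u(b))\le\sqrt{|R|}.
\]
For such a rectangle, the noise between $a$ and $b$ is large enough to affect whether there is a collision near $b$. Let $N(\Lambda)$ be the largest $k$ for which $\St_T$ contains low rectangles $[a_1,b_1],\dots,[a_k,b_k]$, each of area at least $e^{-\Lambda}$, with $b_i\le a_{i+1}$ for all $i$. Each of them lasts a time at least $e^{-\Lambda/2}$, so $N(\Lambda)\le Te^{\Lambda/2}$.

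\begin{definition}
A solution $u$ is \emph{regular} if for all $T>0$ and $\theta\in(0,1]$ there is a constant $C$ such that \eqref{eq:corner} and the following hold in $\St_T$.
\begin{enumerate}
\item[(R1)] For every $\rho>0$, the intersection of $\{u\le\rho\}$ with any characteristic is covered by $C$ segments of length $\rho^{2-\theta}$.
\item[(R2)] If $Q$ is a square of side $r$ and $\rho^2\le r\le1$, then $Q\cap\{u\le\rho\}$ meets at most $C\rho^{-1-\theta}\sqrt r$ cells of mesh $\rho^2$.
\item[(R3)] $N(\Lambda)=o(\log\Lambda)$ as $\Lambda\to\infty$.
\end{enumerate}
\end{definition}

In the setting of (R2) we have
\begin{equation}\label{eq:area}
|Q\cap\{u\le\rho\}|\le C\rho^{3-\theta}\sqrt r.
\end{equation}
By subdivision, (R2) and \eqref{eq:area} also hold when $r\ge1$ and both $r$ and $\rho$ stay bounded.

\subsection{Domination by Brownian Loops}

Let $\B$ be the $\sigma$-finite law of $\phi=c+B$ on $C(\I)$, where $B$ is a Brownian bridge on $[0,J]$ and $c$ is distributed according to Lebesgue measure. With $\|\cdot\|$ the norm of $L^2(\I)$, put
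\[
\B^+(d\phi)=\mathbf 1_{\{\phi\ge0\}}\,e^{-\|\phi\|^2/2}\,\B(d\phi).
\]
The noise heats the string at a constant rate. To compensate for this, let
\[
\sigma(t)=\sqrt{t/2},\qquad U=u/\sigma.
\]
For $\Gamma:\I\to(0,\infty)$, write $U_\Gamma(x)=U(\Gamma(x),x)$.

\begin{prop}\label{prop:trace}
For any penalization, the laws of $u_n$ are tight in $C([0,\infty)\times\I)$. Suppose that $u$ is a subsequential limit in law, and let $T,\eps>0$. Then there are constants $t_0\in(0,T/2)$ and $K<\infty$, and an event $\A$ with $\PP(\A)\ge1-\eps$, with the following properties. On $\A$ we have $u>0$ in $\St_{2t_0}$. For every $1$-Lipschitz $\Gamma:\I\to[t_0,T]$,
\[
\PP\big(\A\cap\{U_\Gamma\in\cdot\,\}\big)\le K\,\B^+.
\]
\end{prop}

The proof is in the appendix. We use the proposition in two ways.

First, the integral of $e^{-\|c+B\|^2/2}$ over $c$ is bounded, and on an arc of length $J/2$ a bridge has bounded density with respect to Wiener measure. So under $e^{-\|\phi\|^2/2}\B$, the increments of $\phi$ along such an arc, in either direction, are dominated by a constant times Wiener measure. Hence the same is true of $U_\Gamma$ on $\A$.

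Second, let $z_1,\dots,z_k$ lie on the graph of $\Gamma$, and suppose that their $x$-coordinates cut $\I$ into arcs of lengths $l_1,\dots,l_k$. The transition density of Brownian motion killed at zero is at most $Cyy'l^{-3/2}$ from $y$ to $y'$ in time $l$. Integrating over the values at the $z_i$ gives
\begin{equation}\label{eq:points}
\PP\big(\A\cap\{u(z_i)\le\rho_i\text{ for all }i\}\big)\le C_k\prod_{i=1}^k\rho_i^3\,l_i^{-3/2}.
\end{equation}
In particular, \eqref{eq:points} applies to points on a \emph{staircase} in $\{t_0\le t\le T\}$. By this we mean a path of length at most $J/2$, made of characteristic segments, along which $\xi$ is nondecreasing and $\eta$ is nonincreasing. The arc which closes the loop then has length at least $J/2$, and its factor can be dropped.

\section{Proof of Theorem \ref{th:1}: Uniqueness}\label{sec:uniq}

\subsection{Outline and Preliminaries}

This section proves the following deterministic statement.

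\begin{prop}\label{prop:uniq}
Let $u,v$ be elastic solutions of \eqref{eq:mild} with the same $w$. If $u$ is regular, then $u=v$.
\end{prop}

We will show that a difference between $u$ and $v$ at a point must come from a difference, not much smaller, at the bottom of a low rectangle in its past. Repeating this produces more low rectangles than (R3) allows.

Fix $T$ and work in $\St_T$. Choose $\beta\in(\frac12,1)$ so that \eqref{eq:elastic} holds for both solutions. Fix $\theta>0$ with $4\theta<\min(3-\alpha,2\beta-1)$, and put
\[
\kappa=(2-\theta)\beta-1.
\]
Then $3\theta<\kappa<2\beta-1<1$. By \eqref{eq:mild}, we have $(u-v)(z)=\nu(\LL(z))$ for a signed measure $\nu$ which charges no characteristic. Let
\[
\Delta(z)=\max_{\LL(z)}|u-v|.
\]
This function is continuous and increasing, and it vanishes at $t=0$. Since $u_0>0$, a small cell which contains a point where $u$ is small lies in $\{t>0\}$. We will use four observations.

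\smallskip
\emph{(a) Small rectangles.} Suppose that $R$ has sides at most $h$, and that $|u-v|\le\delta$ on its lower sides. Then
\begin{equation}\label{eq:cell}
|\nu(R')|\le C(\delta+h^\beta)\quad\text{for every rectangle }R'\subset R.
\end{equation}
If $R'$ has the same bottom corner as $R$, this follows from \eqref{eq:elastic}, because $\nu(R')=u[R']-v[R']$ and $|\pen_u(R')-\pen_v(R')|\le3\delta$. The general case follows by inclusion and exclusion.

\smallskip
\emph{(b) Trimmed cells.} Let $E\subset\LL(z)$ be compact, with $\Delta\le\delta$ on $E$. If a cell $Q\subset\{t\ge0\}$ of mesh $h$ meets $E$, its \emph{trimmed cell} is the smallest rectangle which has the same bottom corner as $Q$ and contains $Q\cap E$. It lies in $\LL(z)$, and each of its lower sides is in the past of a point of $E$. So \eqref{eq:cell} holds for it.

\smallskip
\emph{(c) Away from zero.} On the set where $u>0$ and $|u-v|\le u/2$, neither solution vanishes. There, by Assumption (iii),
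\begin{equation}\label{eq:density}
|\nu|(dz)\le Cu^{-\alpha-1}|u-v|\,dz.
\end{equation}

\smallskip
\emph{(d) Gronwall's inequality.} Let $G$ be a bounded set which contains the backward cone of each of its points, and let $q\ge0$. If
\[
|u-v|(y)\le A+\int_{\LL(y)}q\,|u-v|\qquad(y\in G),
\]
then $|u-v|\le A\exp\int_Gq$ on $G$. To see this, apply the usual inequality to the supremum of $|u-v|$ over $G\cap\St_t$.

\subsection{A Stability Lemma}

\begin{lemma}\label{lem:stab}
There exist $c,\delta_0\in(0,1)$ with the following property. Let $z\in\St_T$, $\Delta(z)\le\delta_0$ and $0<\delta\le\delta_0$. Suppose that $\LL(z)$ contains no rectangle $[a,b]$ which is low for $u$, has area at least $\delta^2$, and satisfies $\Delta(a)>\delta$. Then $\Delta(z)\le\delta^c$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $z$, $\delta$ or $\delta_0$. Put
\[
G=\LL(z)\cap\{\Delta\le\delta\},\qquad H=\LL(z)\setminus G,\qquad \eps=\delta^{\theta/2},
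\]
and let $M=1+\max_{\St_T}u$.

\smallskip
\emph{Step 1: removing $G$.} Let $E=G\cap\{u\le2\delta\}$, and let $\tilde E$ be the union of its trimmed cells of mesh $\delta$. By (R2) with $\rho=\sqrt\delta$, there are at most $C\delta^{-(1+\theta)/2}$ of these cells. If $B\subset\LL(z)$ is a rectangle or a backward cone, \eqref{eq:cell} gives
\[
|\nu(B\cap\tilde E)|\le C\delta^{\beta-(1+\theta)/2}\le C\delta^{3\theta/2}.
\]
On $G\setminus E$ we use \eqref{eq:density} and \eqref{eq:area}, and sum over dyadic levels $\rho$ of $u$:
\[
|\nu|(G\setminus E)\le C\delta\sum_{\rho\ge\delta}\rho^{2-\alpha-\theta}\le C\delta^{3-\alpha-\theta}\le C\delta^{3\theta}.
\]
Let $\nu'$ be the restriction of $\nu$ to $H\setminus\tilde E$. If $\delta_0$ is small, then for all such $B$,
\begin{equation}\label{eq:nuprime}
|\nu(B)-\nu'(B)|\le\eps^2.
\end{equation}

\smallskip
\emph{Step 2: the geometry of $H$.} Let $b\in\LL(z)$ and $\max(u(b),\delta)\le\rho\le2M$. Define
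\[
H_\rho(b)=H\cap\LL(b)\cap\{u\le\rho\}.
\]
If $a\in H_\rho(b)$, then $|[a,b]|<\rho^2$, since otherwise $[a,b]$ would be one of the excluded rectangles. By \eqref{eq:corner}, we have $u\le C\rho^{1-\theta/4}$ at the side corners of $[a,b]$. These corners lie on the two characteristics through $b$, and they determine $a$. Applying (R1) with $\theta/2$ on both lines, we find a constant $m$ such that
\begin{equation}\label{eq:few}
H_\rho(b)\text{ is covered by at most $m$ cells of mesh }\rho^{2-\theta}.
\end{equation}
Now use \eqref{eq:few} at the levels $\rho,2\rho,4\rho,\dots$. Since $3-\alpha-2\theta>0$,
\begin{equation}\label{eq:qint}
\int_{H\cap\LL(b)\cap\{u>\rho/2\}}u^{-\alpha-1}\le C\sum_{i\ge0:\ 2^i\rho\le2M}(2^i\rho)^{3-\alpha-2\theta}\le C.
\end{equation}

\smallskip
\emph{Step 3: points near zero.} Let $b\in\LL(z)$ and $\rho=\max(u(b),2\Delta(b),\eps)$. We claim that if $\rho$ is below a small constant $\rho_*$, then
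\begin{equation}\label{eq:step3}
\Delta(b)\le C\rho^{1+\kappa}.
\end{equation}

List the cells in \eqref{eq:few} as $Q_1,\dots,Q_k$, in the lexicographic order of their bottom corners $a_1,\dots,a_k$. For $1\le j\le k+1$, let $G_j$ be the set of $y\in\LL(b)$ which do not strictly exceed any of $a_j,\dots,a_k$ in both coordinates. The set $G_j$ contains the backward cone of each of its points. It also contains the part of the lower sides of $Q_j$ which lies in $\LL(b)$. Finally, $G_{k+1}=\LL(b)$. Let $M_j=\sup_{G_j}|u-v|$.

Let $y\in G_j$. If $i\ge j$, the set $Q_i\cap\LL(y)$ is null for $\nu$. If $i<j$, then \eqref{eq:cell} and \eqref{eq:nuprime} give
\[
|\nu'(Q_i\cap\LL(y))|\le\eps^2+C(M_i+\rho^{1+\kappa}).
\]
On the rest of $H\cap\LL(y)$ we have $u>\rho\ge2|u-v|$, so \eqref{eq:density} applies. As $\eps^2\le\rho^{1+\kappa}$, we obtain
\[
|u-v|(y)\le C\Big(\rho^{1+\kappa}+\sum_{i<j}M_i\Big)+C\int_{H\cap\LL(y)\cap\{u>\rho\}}u^{-\alpha-1}|u-v|.
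\]
By (d) and \eqref{eq:qint}, $M_j\le C(\rho^{1+\kappa}+\sum_{i<j}M_i)$. Since $k\le m$, this proves \eqref{eq:step3}.

Decrease $\rho_*$ so that the right side of \eqref{eq:step3} is at most $\rho/4$. Then decrease $\delta_0$ so that $2\Delta(z)$ and $\eps$ are below $\rho_*$. If $u(b)<\rho_*$, it follows that $\Delta(b)\le\rho/4$, and hence that $\rho=\max(u(b),\eps)$. If $u(b)\ge\rho_*$, then $\Delta(b)\le u(b)/2$ directly. So for all $b\in\LL(z)$,
\begin{equation}\label{eq:dichotomy}
\Delta(b)\le C\eps^{1+\kappa}\ \text{ if }u(b)\le\eps,\qquad \Delta(b)\le u(b)/2\ \text{ if }u(b)>\eps.
\end{equation}

\smallskip
\emph{Step 4: induction on the height.} Let $\rho_j=2^j\eps$, stopping at the first $j$ with $\rho_j\ge M$. Put
\[
D_j=\sup\{\Delta(b):b\in\LL(z),\ u(b)\le\rho_j\},
\]
with $\sup\emptyset=0$. Fix $j\ge1$ and a point $b$ as in this supremum, and let $y\in\LL(b)$. By \eqref{eq:few}, the set $H_{\rho_j}(b)$ lies in $m$ squares of side $r=\rho_j^{2-\theta}$. We split $\nu'(\LL(y))$ into three parts.

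The first part comes from the trimmed cells of mesh $\eps^2$ for the closure of $H_\eps(b)$. By (R2) there are at most $C\eps^{-1-\theta}\sqrt r$ of them. By \eqref{eq:dichotomy}, \eqref{eq:cell} and \eqref{eq:nuprime}, each contributes at most $C\eps^{1+\kappa}$.

On the rest of $H\cap\LL(y)$ we have $u>\eps$, so \eqref{eq:density} holds by \eqref{eq:dichotomy}. The second part comes from the levels $\rho_{i-1}<u\le\rho_i$ with $1\le i<j$. By \eqref{eq:area}, level $i$ contributes at most $C\sqrt r\,\rho_i^{2-\alpha-\theta}D_i$.

The third part comes from $\{u>\rho_j/2\}$, and is absorbed using (d) and \eqref{eq:qint}. Since $\eps^2\le\sqrt r\,\eps^{\kappa-\theta}$, the error in \eqref{eq:nuprime} is no larger than the bound on the first part. Therefore
\[
D_j\le C\rho_j^{1-\theta/2}\Big(\eps^{\kappa-\theta}+\sum_{1\le i<j}\rho_i^{2-\alpha-\theta}D_i\Big).
\]
In terms of $d_j=\rho_j^{\theta/2-1}D_j$, this says that
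\[
d_j\le C\eps^{\kappa-\theta}+C\sum_{1\le i<j}\rho_i^{3-\alpha-3\theta/2}d_i.
\]
The coefficients have a bounded sum, so $d_j\le C\eps^{\kappa-\theta}$ for all $j$. The last value of $j$ gives $\Delta(z)\le C\eps^{2\theta}=C\delta^{\theta^2}$. The lemma follows with $c=\theta^2/2$.
\end{proof}

\subsection{Proposition \ref{prop:uniq}, Conclusion}

Suppose that $u\ne v$ in $\St_T$. By continuity there is a point $z_0$ with $0<\Delta(z_0)\le\delta_0$. Given $z_k$ with $0<\Delta(z_k)\le\delta_0$, put $\delta=\Delta(z_k)^{2/c}$. The conclusion of Lemma \ref{lem:stab} fails at $z_k$. So $\LL(z_k)$ contains a low rectangle of area at least $\delta^2$ whose bottom corner $z_{k+1}$ satisfies $\Delta(z_{k+1})>\delta$.

After $k$ steps we have a chain of $k$ low rectangles, each of area at least $\exp(-C(2/c)^k)$. Thus $N(C(2/c)^k)\ge k$ for all $k$. This contradicts (R3), and Proposition \ref{prop:uniq} is proved.

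\section{Proof of Theorem \ref{th:2}, and Existence}\label{sec:exist}

\subsection{Outline and Preliminaries}

By Proposition \ref{prop:trace}, the pairs $(u_n,w)$ are tight. In this section $(u,w)$ is any subsequential limit in law.

\begin{prop}\label{prop:limit}
Almost surely, $u$ is a regular elastic solution of \eqref{eq:mild}.
\end{prop}

Fix $T$, and apply Proposition \ref{prop:trace} with $T+2$ in place of $T$. Since $\eps$ is arbitrary, it is enough to argue on $\A$. There $u$ is bounded away from zero in $\St_{2t_0}$. So the points of $\St_T$ where $u$ is small lie, together with small neighborhoods, in
\[
\St'=\{\tfrac32t_0\le t\le T+1\}.
\]
By periodicity, union bounds need only be taken over a bounded range of $x$.

We first check that $u$ is a solution. Proposition \ref{prop:trace} shows that $u(z)>0$ almost surely for each $z$. Hence $u\ge0$, and $\{u=0\}$ has zero area. By Skorokhod's representation we may assume that the convergence is almost sure and locally uniform.

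Consider the positive measures $m_n=(f_n(u_n)+C_0)\,dz$. The masses $m_n(\LL(z))$ converge to the continuous function $u(z)-w(z)+C_0|\LL(z)|$. So a subsequence of $m_n$ has a vague limit $m$. Comparing $\LL(z)$ with slightly larger cones shows that $m(\LL(z))$ equals this function. On the open set $\{u>0\}$ we have $m=(f(u)+C_0)\,dz$. Thus \eqref{eq:mild} holds, with $\mu$ equal to twice the restriction of $m$ to $\{u=0\}$. In particular \eqref{eq:corner} holds.

\subsection{Regularity Lemmas}

Two nearby points either lie on a common $1$-Lipschitz graph, or are joined by two characteristic segments. So on $\A$, in $\{t_0\le t\le T+2\}$, the increments of $U$ have Gaussian tails on the scale $|z-z'|^{1/2}$. Chaining gives
\begin{equation}\label{eq:modulus}
|u(z)-u(z')|\le C\omega(|z-z'|).
\end{equation}
This also holds in $\St_{2t_0}$ by \eqref{eq:noise}, since $u-w$ is Lipschitz there.

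For a continuous path $p$ on $[0,s]$, define
\[
\ell(p)=p(0)-\min p,\qquad O_\rho(p)=\operatorname{Leb}\Big\{s'\le s:\ p(s')-\min_{[0,s']}p\le\rho\Big\}.
\]
The next lemma is a quantitative form of L\'evy's identification of the Brownian minimum with a local time.

\begin{lemma}\label{lem:levy}
Let $\theta>0$. Almost surely on $\A$, the following holds for all small $r$. Let $p$ be the restriction of $U$ to a characteristic segment in $\St'$ of length at most $r$, run in either direction. Then for $r\le\rho\le\sqrt r$,
\[
\Big|\frac{O_\rho(p)}{2\rho}-\ell(p)\Big|\le Cr^{1/4-\theta}\rho^{1/2}.
\]
Moreover $O_\rho(p)\le C\rho\,r^{1/2-\theta}$ for all $\rho\ge r$.
\end{lemma}

\begin{proof}
First let $p$ be a Brownian motion on $[0,s]$, with $s\le2r$ and $\rho\le2\sqrt r$. Apply It\^o's formula to $\Psi(p(s')-\min_{[0,s']}p)$, where $\Psi(0)=0$ and $\Psi'(y)=(1-y/\rho)^+$. This gives
\[
|O_\rho(p)/(2\rho)-\ell(p)|\le\rho+|M_s|,
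\]
where $M$ is a martingale with $\langle M\rangle_s\le O_\rho(p)\le2r$. By the Burkholder--Davis--Gundy inequality, the $L^k$ norm of $O_\rho(p)$ is at most $C_k\rho\sqrt r$, for every $k$. A second application bounds the $L^k$ norm of $\rho+|M_s|$ by $C_kr^{1/4}\rho^{1/2}$.

By domination, the same moment bounds hold for $U$ on $\A$. Take $k$ large. The Borel--Cantelli lemma gives the first assertion for dyadic $r$, for segments with endpoints in $r^{10}\Z^2$, and for $\rho\in r^3\Z\cap[r/4,2\sqrt r]$.

A general segment is within $r^{10}$ of one of these. By \eqref{eq:modulus}, the two paths differ by at most $r^4$. So, up to an error $2r^{10}$, the value of $O_\rho$ for the general segment lies between its values for the grid segment at two grid levels within $2r^3$ of $\rho$. The first assertion follows. The second follows from the first and \eqref{eq:modulus} if $\rho\le\sqrt r$, and from $O_\rho\le r$ otherwise.
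\end{proof}

\begin{lemma}\label{lem:R12}
Properties (R1) and (R2) hold almost surely.
\end{lemma}

\begin{proof}
For (R1), it suffices to treat small $\rho$ and segments of length $J/4$. Choose $k$ with $(k-1)\theta>4$. For dyadic $\rho$, consider $k$-tuples of points of $\rho^2\Z^2$ on a characteristic segment of length $J/2$, with gaps at least $\rho^{2-\theta}/8$. By \eqref{eq:points}, the probability on $\A$ that $u\le\rho\log^2(1/\rho)$ on some such tuple is at most
\[
C\rho^{-4}\big(\rho\log^2\tfrac1\rho\big)^{3k}\Big(\sum_{j\ge\rho^{-\theta}/8}(j\rho^2)^{-3/2}\Big)^{k-1}\le C\rho^{-1+(k-1)\theta/2}\log^{6k}\tfrac1\rho.
\]
This is summable. Now round to the grid and use \eqref{eq:modulus}. For all small $\rho$, no segment of length $J/4$ contains $k$ points of $\{u\le\rho\}$ with gaps at least $\rho^{2-\theta}$. This proves (R1).

For (R2), we may assume that $r$ is small. Let $n(r,\rho)$ be the largest number of cells in question. Suppose first that $\rho^2\le r\le\rho$, and shift coordinates so that $Q=[0,r]^2$. If $(\xi,\eta)\in Q$ and $u(\xi,\eta)\le\rho$, then \eqref{eq:corner} gives
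\[
u(\xi,0)\le u(\xi',0)+C\omega(\rho^2)\qquad(0\le\xi'\le\xi).
\]
On $Q$, the field $U$ is within $Cr$ of a constant multiple of $u$. So by \eqref{eq:modulus}, the path $p=U(\cdot,0)$ stays within $C\omega(\rho^2)$ of its running minimum across the column of cells containing $\xi$. By Lemma \ref{lem:levy}, the number of such columns is at most
\[
2+\rho^{-2}O_{C\omega(\rho^2)}(p)\le C\rho^{-1-3\theta}\sqrt r.
\]
In each column, project the points of $\{u\le\rho\}$ onto one edge. By \eqref{eq:modulus} and (R1), they meet at most $C\rho^{-2\theta}$ cells. Hence $n(r,\rho)\le C\rho^{-1-5\theta}\sqrt r$.

If $r>\rho$, we first cover $Q\cap\{u\le\sqrt\rho\}$ by cells of mesh $\rho$. This gives
\[
n(r,\rho)\le n(r,\sqrt\rho)\,n(\rho,\rho)\le C\rho^{-1/2-5\theta}\,n(r,\sqrt\rho).
\]
After $j=O(\log\log\frac1\rho)$ iterations we reach the first case. Therefore
\[
n(r,\rho)\le C^{j+1}\rho^{-1-10\theta}\sqrt r\le C\rho^{-1-11\theta}\sqrt r.
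\]
Since $\theta$ is arbitrary, (R2) follows.
\end{proof}

\subsection{A Counting Lemma}

By \eqref{eq:points}, one expects about one low rectangle of each dyadic shape, so low rectangles cannot be ruled out. We show instead that two consecutive ones cannot fit in a small region.

\begin{lemma}\label{lem:three}
Almost surely, the following holds for all large $\Lambda$. Let $z_0\le z_1\le z_2$ be points of $\St_T$ such that $[z_0,z_1]$ and $[z_1,z_2]$ are low and have area at least $e^{-\Lambda}$. Then $|z_2-z_0|>\Lambda^{-60}$.
\end{lemma}

\begin{proof}
It suffices to exclude $|z_2-z_0|\le d:=\Lambda^{-56}$ for large dyadic $\Lambda$. Write $z_i=(\xi_i,\eta_i)$, and suppose first that $\xi_1-\xi_0\ge\xi_2-\xi_1$. Let $l,r,s$ be the numbers $\xi_1-\xi_0$, $\xi_2-\xi_1$, $\eta_2-\eta_1$, rounded down to powers of two. They lie in $[e^{-\Lambda}/2,d]$, so there are at most $C\Lambda^3$ choices for them. Consider the staircase through
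\[
(\xi_0,\eta_2),\quad(\xi_1,\eta_2),\quad(\xi_1,\eta_1),\quad(\xi_2,\eta_1).
\]
The last three points are corners of the low rectangle $[z_1,z_2]$. By \eqref{eq:corner}, we have $u\le C\omega(rs)$ at each of them. The first point is a side corner of $[z_0,z_2]$, which is also low and has area at most $4ld$. So $u\le C\omega(ld)$ there.

Round $\xi_1,\xi_2,\eta_1,\eta_2$ to multiples of $rs$, and $\xi_0$ to a multiple of $ld$. Note that $rs\le d\min(r,s)\le ld$. We obtain a staircase whose gaps are comparable to $l,s,r$. By \eqref{eq:modulus}, for large $\Lambda$ we have $u\le\Lambda^2\sqrt{ld}$ at its first point, and $u\le\Lambda^2\sqrt{rs}$ at the other three.

For given $l,r,s$, the number of rounded staircases is at most
\[
C(rs)^{-2}\cdot s^{-1}\cdot r^{-1}\cdot d^{-1}.
\]
By \eqref{eq:points}, each of them satisfies these four bounds, on $\A$, with probability at most
\[
C\Lambda^{24}(rs)^{9/2}(ld)^{3/2}(lsr)^{-3/2}=C\Lambda^{24}(rs)^3d^{3/2}.
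\]
The total probability is at most $C\Lambda^{27}d^{1/2}=C/\Lambda$, which is summable over dyadic $\Lambda$.

If $\xi_1-\xi_0<\xi_2-\xi_1$, let $r,s$ be the rounded sides of $[z_0,z_1]$, and let $l$ be the rounded value of $\xi_2-\xi_1$. The same computation applies to the staircase through $(\xi_0,\eta_1)$, $(\xi_1,\eta_1)$, $(\xi_1,\eta_0)$, $(\xi_2,\eta_0)$, with the last point in the role of the first.
\end{proof}

\begin{lemma}\label{lem:R3}
Property (R3) holds almost surely.
\end{lemma}

\begin{proof}
Let $\Lambda$ be large, put $d=\Lambda^{-60}$, and take a chain of $N(\Lambda)$ low rectangles of area at least $e^{-\Lambda}$. At most $N(240\log\Lambda)$ of them have area at least $d^4$. Discard these. Then $u\le d^2$ at the top and bottom corners of those which remain.

Let $[a_1,b_1]$ and $[a_2,b_2]$ be consecutive remaining rectangles. If the first has the smaller area, then $[b_1,b_2]$ is low. Otherwise $[a_1,a_2]$ is low. In either case Lemma \ref{lem:three} gives $|b_2-a_1|>d$. So the bottom corners of every second remaining rectangle form a chain $y_1\le y_2\le\cdots$ with
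\[
|y_{j+1}-y_j|>d,\qquad u(y_j)\le d^2.
\]

Let $m$ be an integer bound for the constant in (R1) with $\theta=1$. We claim that $[y_j,y_{j+m}]$ has area at least $d^4$. If not, its shorter side is at most $d^3$. Project $y_j,\dots,y_{j+m}$ onto a longer side. We get $m+1$ points on a characteristic, with gaps larger than $d$, at which $u\le d^2+C\omega(d^3)\le d/2$. This contradicts (R1).

So the rectangles $[y_1,y_{1+m}],[y_{1+m},y_{1+2m}],\dots$ are low and have area at least $d^4$. There are at most $N(240\log\Lambda)$ of them. We conclude that for large $\Lambda$,
\[
N(\Lambda)+1\le C\big(N(240\log\Lambda)+1\big).
\]
Apply this three times, and then use $N(\Lambda)\le Te^{\Lambda/2}$. The result is $N(\Lambda)\le C(\log\log\Lambda)^{120}$.
\end{proof}

\subsection{The Collisions Are Elastic}

The idea is that a collision preserves the excursions of a wave above its minimum. By Lemma \ref{lem:levy}, these excursions determine both how far the incoming wave falls and how far the outgoing wave rises.

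\begin{lemma}\label{lem:elastic}
Almost surely, $u$ is elastic.
\end{lemma}

\begin{proof}
Choose $\kappa>0$ with $\frac12+4\kappa<2-\frac\alpha2$. Let $R\subset\St_T$ have sides at most $r$. We may assume that $r$ is small. Put $h=r^{1/2+4\kappa}$, and note that $h\ge r$. Since $|f(u)|\le Cu^{-\alpha}$, summing \eqref{eq:area} over dyadic levels gives
\[
\int_R|f(u)|\le Cr^{2-\alpha/2}+C\sqrt r\sum_{\rho\le\sqrt r}\rho^{3-\alpha-\theta}\le Ch
\]
if $\theta$ is small. So by \eqref{eq:incr} and \eqref{eq:noise},
\begin{equation}\label{eq:local}
u[R']=\tfrac12\mu(R')+O(h)\quad\text{for every rectangle }R'\subset R.
\end{equation}

Shift coordinates so that $R=[0,r_1]\times[0,r_2]$. Let $p(\xi)=u(\xi,0)$ and $\tilde p(\xi)=u(\xi,r_2)$. Then $\pen_u(R)$ is the negative part of
\begin{equation}\label{eq:freemin}
\min_\xi p(\xi)+\min_\eta\big(u(0,\eta)-u(0,0)\big).
\end{equation}
If $u$ has no zero in $R$, then \eqref{eq:local} and $u\ge0$ show that $u[R]$ and $\pen_u(R)$ are both $O(h)$.

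Otherwise, let $\mathcal K$ be the projection of $R\cap\{u=0\}$ onto the $\xi$-axis, and let $\xi_-,\xi_+$ be its smallest and largest points. Apply \eqref{eq:local} to rectangles whose top or bottom corner is a zero. For $\xi\in\mathcal K$ we get
\begin{equation}\label{eq:records}
p(\xi)\le\min_{[0,\xi]}p+Ch,\qquad \tilde p(\xi)\le\min_{[\xi,r_1]}\tilde p+Ch.
\end{equation}
Also by \eqref{eq:local},
\begin{equation}\label{eq:gaps}
\tilde p-p\text{ varies by $O(h)$ on any interval whose interior misses }\mathcal K.
\end{equation}

On $[\xi_-,\xi_+]$, define
\[
X(\xi)=p(\xi)-\min_{[\xi_-,\xi]}p,\qquad \tilde X(\xi)=\tilde p(\xi)-\min_{[\xi,\xi_+]}\tilde p.
\]
We claim that $X-\tilde X=O(h)$. On $\mathcal K$, both are $O(h)$. Let $(\xi_1,\xi_2)$ be a gap of $\mathcal K$. By \eqref{eq:records} and \eqref{eq:gaps}, each endpoint minimizes both $p$ and $\tilde p$ over the gap, up to $O(h)$. Using \eqref{eq:records} again, we find that in the gap
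\[
X=p-p(\xi_1)+O(h),\qquad \tilde X=\tilde p-\tilde p(\xi_2)+O(h).
\]
Since $p(\xi_1)=p(\xi_2)+O(h)$, the claim follows from \eqref{eq:gaps}.

Let $L=p(\xi_-)-p(\xi_+)$ and $\tilde L=\tilde p(\xi_+)-\tilde p(\xi_-)$. By \eqref{eq:records}, up to $O(h)$ these are the values of $\ell$ for $p$ run forward and $\tilde p$ run backward on $[\xi_-,\xi_+]$. On $R$, the field $U$ is within $Ch$ of a constant multiple of $u$. So by the claim, the corresponding paths $q,\tilde q$ of $U$ satisfy
\[
O_\rho(q)\le O_{\rho+Ch}(\tilde q),\qquad O_\rho(\tilde q)\le O_{\rho+Ch}(q).
\]
Take $\rho=r^{1/2+2\kappa}$. Lemma \ref{lem:levy} with $\theta=\kappa/2$, together with \eqref{eq:modulus}, gives
\begin{equation}\label{eq:LL}
|L-\tilde L|\le C\Big(h+\frac h\rho\,\omega(r)+r^{1/4-\kappa/2}\rho^{1/2}\Big)\le Cr^{(1+\kappa)/2}.
\end{equation}

By \eqref{eq:gaps}, we have $u[R]=L+\tilde L+O(h)$. It remains to compute \eqref{eq:freemin}. By \eqref{eq:records} and \eqref{eq:gaps}, its first term is $p(\xi_+)+O(h)$. Since $\mu$ vanishes on $[0,\xi_-]\times[0,r_2]$,
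\[
u(0,\eta)-u(0,0)=u(\xi_-,\eta)-p(\xi_-)+O(h).
\]
The minimum of $u(\xi_-,\cdot)$ is zero, so the second term of \eqref{eq:freemin} is $-p(\xi_-)+O(h)$. As $L\ge-Ch$, we get $\pen_u(R)=L+O(h)$. Now \eqref{eq:LL} gives \eqref{eq:elastic} with $\beta=(1+\kappa)/2$.
\end{proof}

Lemmas \ref{lem:R12}, \ref{lem:R3} and \ref{lem:elastic} prove Proposition \ref{prop:limit}.

\subsection{Theorems \ref{th:1} and \ref{th:2}, Conclusion}

We follow Gy\"ongy and Krylov \cite{GK96}. For any two subsequences, the triples $(u_{n_k},u_{m_k},w)$ are tight. Let $(u,v,w)$ be a limit in law. By Proposition \ref{prop:limit}, both $u$ and $v$ are regular elastic solutions for $w$. By Proposition \ref{prop:uniq}, $u=v$ almost surely. Hence $(u_n)$ is Cauchy in probability on the original space.

Its limit $u$ is adapted, and is almost surely a regular elastic solution. On that event, Proposition \ref{prop:uniq} excludes every other elastic solution. In particular, the limit does not depend on the penalization. Since at least one penalization exists, both theorems are proved.

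\section{Proof of Theorem \ref{th:3}}\label{sec:zeros}

For (i) we use a first moment argument, as in \cite{DMZ06}. Fix $d>0$. Suppose that at some time $t\le T$ there are three zeros on $\I$ at mutual distances at least $d$. Round $t$ and the three positions to multiples of $\rho^2$. By \eqref{eq:modulus}, for small $\rho$ we have $u\le\rho\log^2(1/\rho)$ at the rounded points. There are $O(\rho^{-8})$ rounded configurations. By \eqref{eq:points}, each occurs on $\A$ with probability $O(\rho^9\log^{18}(1/\rho))$. Letting $\rho\to0$, and then $d\to0$, proves (i).

By (R2), the zeros in a bounded region meet at most $Ch^{-(1+\theta)/2}$ cells of mesh $h$. So the dimension is at most $1/2$. By \eqref{eq:incr}, \eqref{eq:noise} and \eqref{eq:modulus}, we have $\mu(Q)\le C\omega(r)$ for squares $Q$ of side $r$. If $\mu\ne0$, the mass distribution principle gives the matching lower bound. This proves (ii).

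Finally, if $f\le0$ and $\mu=0$, then $w\ge u\ge0$ everywhere. But
\[
\int_\I w(t,x)\,dx=\int_\I u_0+t\int_\I u_1+\sqrt J\int_0^tB(s)\,ds
\]
for a Brownian motion $B$. By scaling and the zero-one law, $t^{-3/2}\int_0^tB$ is almost surely unbounded below as $t\to\infty$. So $w$ almost surely takes negative values, which proves (iii).

\appendix
\section{Proof of Proposition \ref{prop:trace}}

In this appendix, integrals are taken in the variables $(t,x)$. Put $\gamma(t)=1/t$. A direct computation shows that $U=u_n/\sigma$ satisfies
\begin{equation}\label{eq:langevin}
\partial_t^2U+\gamma\,\partial_tU=\partial_x^2U+F(t,U)+\sqrt{2\gamma}\,\dot W
\end{equation}
with the drift
\begin{equation}\label{eq:truedrift}
F(t,y)=\sigma^{-1}f_n(\sigma y)+y/(4t^2).
\end{equation}
This is a Langevin equation at temperature one. For now, fix $0<t_0<T$. Given a $1$-Lipschitz function $\Gamma:\I\to[t_0,T]$, let
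\[
\Omega=\{(t,x):t_0\le t<\Gamma(x)\}.
\]

\subsection{Equation without the Drift}

Let $\M$ be the product of $\B$ and the law of white noise on $\I$. Let $\QQ$ be the $\sigma$-finite law of the solution of \eqref{eq:langevin} on $[t_0,T]$ with $F=0$, when $(U,\partial_tU)(t_0)$ has law $\M$.

Take a real Fourier basis with $-e_k''=\lambda_k^2e_k$ and $\lambda_0=0$. Write $U_k,P_k,W_k$ for the coefficients of $U,\partial_tU,W$. Under $\M$ the coefficients are independent. The variables $P_k$, and $\lambda_kU_k$ for $k\ne0$, are standard normal, while $U_0$ has a multiple of Lebesgue measure as its law. Each mode is a linear Langevin equation, so this remains true at all times under $\QQ$.

\begin{lemma}\label{lem:free}
Under $\QQ$, the law of $U_\Gamma$ is $\B$.
\end{lemma}

\begin{proof}
The field $U$ is the sum of a continuous centered Gaussian field and an independent constant with Lebesgue law. So it suffices to show, for smooth $\varphi$, that $\int\varphi\,dU_\Gamma$ has variance $\int\varphi^2-J^{-1}(\int\varphi)^2$. By continuity we may assume that $\Gamma$ is smooth and $|\Gamma'|<1$.

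Let $(a,b)$ be the smooth solution of the hyperbolic system
\[
a_t=b_x,\qquad b_t=a_x+\gamma b,\qquad (a,b)=(\varphi,0)\text{ on the graph of }\Gamma.
\]
Then
\[
\partial_t(aU_x+bU_t)-\partial_x(aU_t+bU_x)=b\sqrt{2\gamma}\,\dot W.
\]
Integrate this over $\Omega$, first for Fourier truncations of $U$ and $W$, and then pass to the limit. We get
\[
\int\varphi\,dU_\Gamma=\int_{t=t_0}(aU_x+bU_t)\,dx+\iint_\Omega b\sqrt{2\gamma}\,dW.
\]
The variance of the right side is
\[
\int_{t=t_0}(a^2+b^2)\,dx-\frac1J\Big(\int_{t=t_0}a\,dx\Big)^2+\iint_\Omega2\gamma b^2.
\]
Integrating $\partial_t(a^2+b^2)-\partial_x(2ab)=2\gamma b^2$ over $\Omega$ shows that the first and third terms add up to $\int\varphi^2$. Integrating $a_t=b_x$ shows that $\int_{t=t_0}a=\int\varphi$.
\end{proof}

\subsection{Adding a Gradient Drift}

The next lemma is a version of Jarzynski's relation \cite{Jar97} for a curved final surface. We prove it by time reversal, following the idea of Crooks \cite{Cro99}.

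\begin{lemma}\label{lem:jar}
Let $V(t,y)$ be $C^1$. Suppose that $\partial_yV$ is locally Lipschitz, and is Lipschitz in $y$ uniformly in $t$. Let $\PP^*$ be the law of \eqref{eq:langevin} with $F=-\partial_yV$, started from a probability measure $\psi\M$ such that
\[
\psi\le K\exp\Big(-\int V(t_0,U(t_0,x))\,dx\Big).
\]
Then for every measurable $\Phi\ge0$,
\[
\EE^*\Big[\Phi(U_\Gamma)\,e^{-\iint_\Omega(\partial_tV)(t,U)}\Big]\le K\int\Phi(\phi)\,e^{-\int V(\Gamma(x),\phi(x))\,dx}\,\B(d\phi).
\]
\end{lemma}

\begin{proof}
By finite speed of propagation, the left side does not change if we turn off the drift outside $\Omega$. Put $h=-\mathbf 1_\Omega\,\partial_yV(t,U)/\sqrt{2\gamma}$. By Girsanov's theorem, the resulting law is $\psi\,\mathcal E\,\QQ$, where
\[
\mathcal E=\exp\Big(\iint h\,dW-\frac12\iint h^2\Big).
\]
Indeed, given the initial data, $U$ is Gaussian under $\QQ$ and $h$ grows linearly in $U$. So Novikov's condition holds on short time intervals.

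We now reverse time under $\QQ$. Define
\[
d\widehat W_k=dW_k-\sqrt{2\gamma}\,P_k\,dt.
\]
Let $X_k=(\lambda_kU_k,P_k)$, let $S_k(t,s)$ be the propagator of its linear equation, and let $\mathbf e=(0,1)$. For $s<t$, stationarity gives
\[
\EE[X_k(t)\,dW_k(s)]=\sqrt{2\gamma(s)}\,S_k(t,s)\mathbf e\,ds=\sqrt{2\gamma(s)}\,\EE[X_k(t)P_k(s)]\,ds.
\]
So the increments of $\widehat W_k$ before time $t$ are independent of $X_k(t)$ and of the later increments of $W_k$. Thus $\widehat W_k$ is a continuous centered Gaussian process with independent increments. It has the same quadratic variation as $W_k$, so it is a Brownian motion, and it is independent of $X_k(T)$. By translation invariance, $U_0(T)$ is independent of all these Gaussian variables.

This gives a second description of $\QQ$. Choose the data at time $T$ according to $\M$, choose an independent white noise $\widehat W$, and solve
\[
\partial_t^2U-\gamma\,\partial_tU=\partial_x^2U+\sqrt{2\gamma}\,\dot{\widehat W}
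\]
backward in time. Let $\mathcal G$ be generated by the data at time $T$ and by $\widehat W$ outside $\Omega$. Forward light cones from the graph of $\Gamma$ avoid $\Omega$, so $U_\Gamma$ is $\mathcal G$-measurable. Define $\widehat{\mathcal E}$ as we defined $\mathcal E$, but with the backward It\^o integral against $\widehat W$. Given $\mathcal G$, the restriction of $\widehat W$ to $\Omega$ is still a white noise, and $h$ vanishes outside $\Omega$. Hence
\begin{equation}\label{eq:backward}
\EE_\QQ[\widehat{\mathcal E}\mid\mathcal G]\le1.
\end{equation}

We claim that
\begin{equation}\label{eq:crooks}
\iint h\,dW-\iint h\,d\widehat W=\int_{t=t_0}V\,dx-\int_{t=\Gamma(x)}V\,dx+\iint_\Omega\partial_tV,
\end{equation}
where $V$ and $\partial_tV$ are evaluated at $(t,U(t,x))$. To prove this, replace $U,W,\widehat W$ by their projections on the frequencies up to $m$. Write $U^m$ for the projection of $U$, and $h^m$ for the corresponding integrand. Since $U^m$ is $C^1$ in time, each Fourier coefficient of $h^m$ has bounded variation in time. So the forward and backward integrals are both Stieltjes integrals, and their difference is
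\[
\iint h^m\sqrt{2\gamma}\,\partial_tU^m=-\iint_\Omega\partial_yV(t,U^m)\,\partial_tU^m.
\]
By the chain rule, this is the right side of \eqref{eq:crooks} for $U^m$. Since $U$ is H\"older continuous, $U^m\to U$ uniformly. So the projections of $h^m$ converge to $h$ in $L^2$, and both stochastic integrals converge in measure on sets of finite $\QQ$-measure. This proves \eqref{eq:crooks}.

By \eqref{eq:crooks} and the bound on $\psi$,
\[
\psi\,\mathcal E\,e^{-\iint_\Omega\partial_tV}\le K\,\widehat{\mathcal E}\,e^{-\int V(\Gamma(x),U_\Gamma(x))\,dx}.
\]
Multiply by $\Phi(U_\Gamma)$, integrate, and use \eqref{eq:backward} and Lemma \ref{lem:free}.
\end{proof}

\subsection{The Initial Law}

From now on $n$ is large. Fix $\eps>0$, and let $c_0=\min u_0$. Let $\bar u_n$ and $\bar u$ solve \eqref{eq:pen} with the drifts $f_n(y\vee\frac{c_0}4)$ and $f(y\vee\frac{c_0}4)$. These drifts are uniformly bounded, so both solutions are within $Ct^2$ of $w$. We may therefore choose $t_0<T/2$ so that, with probability at least $1-\eps$,
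\begin{equation}\label{eq:early}
u_n=\bar u_n\ge c_0/2\quad\text{and}\quad\bar u\ge c_0/2\quad\text{in }\St_{2t_0}.
\end{equation}
The drifts also converge uniformly. By Girsanov's theorem, the law of $\bar u_n$ in $\St_{2t_0}$ converges in total variation to that of $\bar u$, which is absolutely continuous with respect to that of $w$.

For $U=w/\sigma$, the vectors $(\lambda_kU_k,P_k)(t_0)$ with $k\ne0$ are independent nondegenerate Gaussians. Their covariances are $\mathrm{Id}+O(1/\lambda_k)$. This is because $\sin^2(\lambda s)$ and $\cos^2(\lambda s)$ have integral $t_0/2+O(1/\lambda)$ over $[0,t_0]$, while $\sin(\lambda s)\cos(\lambda s)$ has integral $O(1/\lambda)$. Their means are square summable by Assumption (i). The pair $(U_0,P_0)(t_0)$ is independent of them and has a density. By Kakutani's theorem on product measures, the law of $(U,\partial_tU)(t_0)$ is absolutely continuous with respect to $\M$.

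The same is therefore true for $U=\bar u/\sigma$. Truncating and normalizing its density, we obtain a bounded probability density $\psi$ with the following two properties. It vanishes unless $U(t_0,\cdot)$ lies between two fixed positive constants. And for $U=u_n/\sigma$, the law of $(U,\partial_tU)(t_0)$ is within $3\eps$ of $\psi\M$ in total variation.

Let $\PP_n$ be the law of \eqref{eq:langevin} on $[t_0,T]$ with the drift \eqref{eq:truedrift}, started from $\psi\M$. By the Markov property, the law of $u_n/\sigma$ on $[t_0,T]$ is within $3\eps$ of $\PP_n$.

\subsection{The Penalization as a Potential}

Let $\zeta:\R\to[0,1]$ be Lipschitz, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. Define
\[
g_n=(f_n+C_0)\zeta,\qquad G_n(y)=\int_y^\infty g_n,\qquad V_n(t,y)=\frac{G_n(\sigma y)}{\sigma^2}+\frac{y^2}2.
\]
The functions $g_n$ and $G_n$ are nonnegative, and $f_n-g_n$ is bounded uniformly in $n$. As $n\to\infty$, $G_n(y)$ stays bounded if $y>0$ and tends to infinity if $y<0$.

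Let $\PP_n^*$ be the law of \eqref{eq:langevin} with $F=-\partial_yV_n$, started from $\psi\M$. Lemma \ref{lem:jar} applies with $K$ independent of $n$. Since $\sigma$ is increasing, we have $\partial_tV_n\le C_1y^-g_n(\sigma y)$ for a constant $C_1$. Put
\[
Y_t=C_1\int_{t_0}^t\!\int_\I U^-g_n(\sigma U),\qquad Z_{n,\Gamma}(\phi)=\exp\Big(-\int_\I\frac{G_n(\sigma\phi)}{\sigma^2}\,dx\Big),
\]
where $\sigma=\sigma(\Gamma(x))$ in the second formula. Lemma \ref{lem:jar} gives
\begin{equation}\label{eq:dom}
\EE_n^*\big[\Phi(U_\Gamma)\,e^{-Y_{\max\Gamma}}\big]\le K\int\Phi(\phi)\,Z_{n,\Gamma}(\phi)\,e^{-\|\phi\|^2/2}\,\B(d\phi).
\end{equation}
Here $Z_{n,\Gamma}\le1$, and $Z_{n,\Gamma}(\phi)\to0$ whenever $\min\phi<0$.

We claim that $Y_T\to0$ in $\PP_n^*$-probability. Let $\Theta(\phi)=(\max\phi^-)e^{-\|\phi\|^2/2}$, and let $\partial_c$ denote differentiation in the direction of constants. For $\Gamma\equiv t$ we have
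\[
Z_{n,t}\int_\I g_n(\sigma\phi)\,dx=\sigma\,\partial_cZ_{n,t}.
\]
So \eqref{eq:dom} and an integration by parts in $c$ give
\begin{align*}
\EE_n^*[1-e^{-Y_T}]=\int_{t_0}^T\EE_n^*[Y_t'e^{-Y_t}]\,dt
&\le C\int_{t_0}^T\!\!\int\Theta\,\partial_cZ_{n,t}\,d\B\,dt\\
&\le C\int_{t_0}^T\!\!\int Z_{n,t}\,|\partial_c\Theta|\,d\B\,dt.
\end{align*}
The function $|\partial_c\Theta|$ is $\B$-integrable, and vanishes almost everywhere outside $\{\min\phi<0\}$. The claim follows by dominated convergence.

By \eqref{eq:dom}, under $e^{-Y_T}\PP_n^*$ the increments of $U$ along $1$-Lipschitz graphs satisfy Brownian moment bounds, uniformly in $n$. Any two nearby points are joined by at most two pieces of such graphs. So these measures are tight by Kolmogorov's criterion. By the claim, $(\PP_n^*)$ is tight as well. Taking $\Phi$ bounded and continuous in \eqref{eq:dom}, we see that every limit $\PP_\infty^*$ satisfies
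\begin{equation}\label{eq:limdom}
\PP_\infty^*(U_\Gamma\in\cdot\,)\le K\,\B^+\quad\text{for all }\Gamma.
\end{equation}

\subsection{Conclusion}

The drifts under $\PP_n$ and $\PP_n^*$ differ by at most $C(1+|U|)$, uniformly in $n$. Let $\tau=T\wedge\inf\{t:Y_t\ge1\}$, and let $\mathcal H(t)$ be the relative entropy of $\PP_n$ with respect to $\PP_n^*$ up to time $t\wedge\tau$. By Girsanov's theorem,
\[
\mathcal H(t)\le C+C\int_{t_0}^t\EE_n\big[\mathbf 1_{\{s<\tau\}}\|U(s)\|^2\big]\,ds<\infty.
\]
The entropy inequality $\EE_n[X]\le\mathcal H+\log\EE_n^*[e^X]$ and \eqref{eq:dom} give
\[
\tfrac14\EE_n\big[\mathbf 1_{\{s<\tau\}}\|U(s)\|^2\big]\le\mathcal H(s)+\log\Big(1+eK\int e^{-\|\phi\|^2/4}\,\B(d\phi)\Big).
\]
The last integral is finite. By Gronwall's inequality, $\mathcal H(T)\le C$ uniformly in $n$.

For any set of paths $E$, the event $E\cup\{\tau<T\}$ is determined by time $\tau$. Applying the entropy inequality to a multiple of its indicator, we get
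\[
\PP_n(E)\,\log\frac1{\PP_n^*(E)+\PP_n^*(\tau<T)}\le C.
\]
Since $\PP_n^*(\tau<T)\to0$, it follows that $(\PP_n)$ is tight. Suppose that $\PP_n\to\PP_\infty$ and $\PP_n^*\to\PP_\infty^*$ along a subsequence. Apply the same bound to small open neighborhoods of a compact $\PP_\infty^*$-null set. This shows that $\PP_\infty$ is absolutely continuous with respect to $\PP_\infty^*$.

The laws of $\bar u_n$ are tight in $\St_{2t_0}$. Together with \eqref{eq:early} and the comparison with $\PP_n$, and since $\eps$ and $T$ are arbitrary, this proves that the laws of $u_n$ are tight.

Finally, let $u$ be a limit in law, and let $\mathcal L$ be the law of $u/\sigma$ on $[t_0,T]$. Pass to a further subsequence along which $\PP_n$ and $\PP_n^*$ converge. Then $\mathcal L$ is within $3\eps$ of $\PP_\infty$ in total variation. So its singular part with respect to $\PP_\infty^*$ has mass at most $3\eps$. Hence there are a constant $K'$ and a set of paths $E$, with $\mathcal L(E)\ge1-4\eps$, on which $\mathcal L\le K'\PP_\infty^*$. Put
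\[
\A=\{u/\sigma\in E\}\cap\{u\ge c_0/2\text{ in }\St_{2t_0}\}.
\]
By \eqref{eq:early}, $\PP(\A)\ge1-5\eps$. The required domination follows from \eqref{eq:limdom}. Replacing $\eps$ by $\eps/5$ completes the proof of Proposition \ref{prop:trace}.

\end{document}
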